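\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Tm}{Theorem}[section]
\newtheorem{La}[Tm]{Lemma}
\newtheorem{Pn}[Tm]{Proposition}
\newtheorem{Cy}[Tm]{Corollary}
\theoremstyle{definition}
\newtheorem{Dn}[Tm]{Definition}
\newtheorem{Rk}[Tm]{Remark}
\newtheorem{Ee}[Tm]{Example}
\def\BR{{\mathbb R}}
\def\BC{{\mathbb C}}
\def\g{\gamma}
\def\s{\sigma}
\def\k{\kappa}
\def\ve{\varepsilon}
\def\vp{\varphi}
\def\p{\partial}
\def\ov{\overline}
\def\la{\langle}
\def\ra{\rangle}
\def\jD{\langle D\rangle}
\def\cH{{\mathcal H}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\title{Alber equation with non-decaying data: global solutions,
uniform bounds and nonlinear stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Short title.} Alber equation with non-decaying data

\begin{abstract}
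The Alber equation, that is, the one-dimensional Hartree equation for density
matrices with contact interaction, is shown to be globally well posed for both
signs of the nonlinearity. The data are arbitrary non-negative operators with
two bounded derivatives on each side. No decay, finite trace, smallness or
stability is assumed. The density grows at most logarithmically. If the
triangular part of the data is bounded, the density obeys an explicit bound,
uniform in space and time, which is attained by the soliton. Penrose stable
homogeneous states are proved to be stable for all times under non-decaying
perturbations.
\end{abstract}

\section{Introduction}

The Alber equation
\begin{equation}\label{1.1}
i\p_t\g=[-\p_x^2+2\s\rho_\g,\,\g],\qquad \rho_\g(x)=\g(x,x),\qquad \g(0)=\g_0,
\end{equation}
where $\g(t)\ge0$ is an operator in $L^2(\BR)$ with kernel $\g(t,x,y)$ and
$\s=\pm1$, models the two-point correlation of a random sea \cite{Al}. There the
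sign is focusing, $\s=-1$. It is also the Hartree equation for a gas of fermions
with contact interaction. In both settings the states of interest fill the whole
line and have infinite trace. The simplest ones are the stationary homogeneous
states $P(D)$, $D=-i\p_x$, which are linearly stable or unstable according to a
Penrose type condition on the spectrum $P$.

The Cauchy problem near homogeneous states was first treated by Lewin and Sabin
\cite{LS1}, for regular interactions. Their global solutions have finite relative
energy or entropy, and the interaction is repulsive or weakly attractive. For
repulsive singular interactions see \cite{CHP,HH}. Local solutions of the focusing
equation (\ref{1.1}) near $P(D)$ were constructed in \cite{AAPS}, where linear
Landau damping was proved and the blow-up alternative remained undecided. Global
solutions on the circle, with finite trace and finite kinetic energy, were
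recently obtained in \cite{At}. Nonlinear stability under localized perturbations
is studied in \cite{BHS,CS,LS2}, in dimension two and higher.

The global results just listed need a finite energy, or a perturbation that decays
at infinity. For an inhomogeneity spread over the whole line, such as a
quasi-periodic or random one, neither is available. To our knowledge it was not
known whether solutions of (\ref{1.1}) are then global, whether the density stays
bounded when the background is unstable, or whether linear stability implies
nonlinear stability. We answer these three questions.

In Section 2 we prove global well-posedness for all $\g_0\ge0$ such that
$\jD^2\g_0\jD^2$ is bounded, with at most logarithmic growth of the density
(Theorem \ref{T1}). If the lower triangular part of $\g_0$ is also bounded, which
holds when the correlations are integrable, the density is bounded for all times
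(Theorem \ref{T2}). In particular, the modulation instability of any smooth,
rapidly decreasing spectrum saturates.

Section 3 deals with Penrose stable spectra. We show that a perturbation of size
$\ve$ in operator norms, with no decay, changes the correlation function at
bounded distances by $O(\ve)$, uniformly in space and time (Theorem \ref{T3}).
This estimate and the bound of Theorem \ref{T2} are uniform in Planck's constant.

The proofs use the operator $D+i\s T\g$, where $T\g$ is the Volterra operator with
kernel $\g$. As a formal expression this is the known Lax operator
$\p+\sum q_j\p^{-1}r_j$ of the vector Schr\"odinger equation \cite{Ma,SS,Za}. We
use the fact that it evolves by the same unitary conjugation as $\g$, so that
operator norms can replace the infinite conserved integrals. A Lax operator with
unitary evolution is exploited for the Calogero--Moser equation in \cite{GL}.
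Volterra operators with a prescribed imaginary part, and the logarithmic loss in
triangular truncation, are classical \cite{GK}; for their use in the local inverse
problem for skew-self-adjoint Dirac systems see \cite{Sa}. The conformal map of
Section 3 appears in the theory of the Benney equations \cite{GT,Za}. We also use
a logarithmic estimate of the type of \cite{BG}, the functional calculus of
\cite{Dy,HS}, and a Gronwall argument modelled on the local Borg--Marchenko theory
of \cite{Si}.

We write $\jD=(1+D^2)^{1/2}$ and $\log_+=\max(\log,0)$. The scalar product in
$L^2=L^2(\BR)$ is linear in the first argument, and $\|\cdot\|$ stands for the norm
in $L^2$ and for the operator norm. For an operator $Q$ we put
$\Im Q=(Q-Q^*)/2i$. By $\|w\|_{\rm ul}$ we denote the supremum of
$\|w\|_{L^2(I)}$ over intervals $I$ of length one.

\section{General case}

For operators in $L^2$ and integers $j\ge0$ put
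\[
\|U\|_j=\|\jD^jU\|,\qquad \|Q\|_{(j)}=\|\jD^jQ\jD^j\|.
\]
Let $\|U\|_1<\infty$. Since $|\psi(x)|^2\le\|\psi\|\,\|\psi'\|$ for $\psi\in H^1$,
there is a continuous $L^2$-valued function $u$ such that
\begin{equation}\label{2.1}
(Uf)(x)=\la f,u(x)\ra,\qquad \|u(x)\|^2\le\|U\|\,\|DU\|.
\end{equation}
If $\|U\|_j<\infty$, then $u$ is of class $C^{j-1}$, and $u^{(l)}$ corresponds in
the same way to $\p^lU$. If $v$ corresponds to $V$, then $UV^*$ has the kernel
$\la v(y),u(x)\ra$. Every $Q$ with $\|Q\|_{(j)}<\infty$, $j\ge1$, has this form with
\begin{equation}\label{2.2}
U=Q\jD^j,\qquad V=\jD^{-j}.
\end{equation}
So the kernel of $Q$ is continuous and bounded by $\|Q\|_{(1)}$, and
$\rho_Q(x)=Q(x,x)$ is well defined. From now on $s\ge2$ is an integer.

\begin{La}\label{L1}
We have
\begin{equation}\label{2.3}
\|\rho_Q\psi\|_{H^s}\le C\|Q\|_{(s)}\|\psi\|_{H^s}.
\end{equation}
If $\|U\|_s<\infty$ and $\rho=\rho_{UU^*}$, then
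\begin{equation}\label{2.4}
\|\rho U\|_s\le C_1(1+\|U\|_s)\log(e+\|U\|_s),
\end{equation}
where $C_1$ depends only on $s$ and on an upper bound for $\|U\|_{s-1}$.
\end{La}

\begin{proof}
Let $\|U\|_1$ and $\|V\|_2$ be finite, and let $I$ be an interval of length one.
Take a smooth function $\chi$, equal to one on $I$ and supported inside an interval
of length $2\pi$. On the latter expand $\chi v=\sum v_ne^{inx}$. Integration by
parts in $2\pi\la f,v_n\ra=\int\chi\,(Vf)e^{inx}dx$ gives
$\|v_n\|\le C(1+|n|)^{-j}\|V\|_j$ for $j=1,2$. On $I$ we have
$\la v(x),u(x)\ra=\sum e^{inx}(Uv_n)(x)$. Hence
\begin{equation}\label{2.5}
\|\la v,u\ra\|_{\rm ul}\le C\|U\|\min\big\{\|V\|_2,\ 1+\|V\|_1\log(e+\|V\|_2)\big\},
\end{equation}
where the second bound is obtained by splitting the sum at $|n|=e+\|V\|_2$.

Next, the Leibniz rule and the inequality
$\|w\psi\|\le C\|w\|_{\rm ul}\|\psi\|_{H^1}$ give
\begin{equation}\label{2.6}
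\|w\psi\|_{H^s}\le C\sum_{j<s}\|w^{(j)}\|_\infty\|\psi\|_{H^{s-j}}
+C\|w^{(s)}\|_{\rm ul}\|\psi\|_{H^1}.
\end{equation}
We apply this to $w=\la v,u\ra$. Replacing $U$ and $V$ by their mollifications in
$x$, we may assume that $u$ and $v$ are smooth. Then $w^{(j)}$ is a combination of
the terms $\la v^{(l)},u^{(j-l)}\ra$. The two terms that contain a derivative of
order $s$ are estimated by (\ref{2.5}), with $\p^sU$ or $\p^sV$ in the place of
$U$. All other terms are estimated pointwise by means of
$\|u^{(l)}(x)\|^2\le\|U\|_l\|U\|_{l+1}$. In view of (\ref{2.2}) this proves
(\ref{2.3}).

Now let $V=U$. The pointwise estimates give $C_1$ for $j\le s-2$ and
$C_1(1+\|U\|_s)$ for $j=s-1,\,s$. The two remaining terms are at most
$C_1\|U\|_s\log(e+\|U\|_s)$. Substituting in (\ref{2.6}) we get (\ref{2.4}).
\end{proof}

\begin{Dn}\label{D1}
A solution of class $s$ of (\ref{1.1}) on an interval containing $0$ is a family of
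self-adjoint operators $\g(t)$, locally bounded in $\|\cdot\|_{(s)}$ and continuous
in $\|\cdot\|_{(1)}$, such that
\begin{equation}\label{2.7}
\g(t)=e^{it\p^2}\g_0e^{-it\p^2}
-2i\s\int_0^te^{i(t-\tau)\p^2}[\rho(\tau),\g(\tau)]e^{-i(t-\tau)\p^2}d\tau,
\end{equation}
where $\rho(t)=\rho_{\g(t)}$.
\end{Dn}

\begin{Pn}\label{P1}
Let $\g_0\ge0$ and $\|\g_0\|_{(s)}<\infty$. Then (\ref{1.1}) has a unique maximal
solution of class $s$. It has the form
\begin{equation}\label{2.8}
\g(t)=W(t)\g_0W(t)^*=U(t)U(t)^*,\qquad U(t):=W(t)\g_0^{1/2},
\end{equation}
where $W(t)$ is the unitary propagator of $\cH(t)=-\p_x^2+2\s\rho(t)$. The solution
extends beyond any bounded interval on which $\|DU(t)\|$ is bounded.
\end{Pn}

\begin{proof}
By (\ref{2.3}),
\begin{equation}\label{2.9}
\|[\rho_Q,Q']\|_{(s)}\le C\|Q\|_{(s)}\|Q'\|_{(s)}.
\end{equation}
The right-hand side of (\ref{2.7}) is Lipschitz in $t$ in the operator norm and
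bounded in $\|\cdot\|_{(2)}$. By interpolation it is continuous in
$\|\cdot\|_{(1)}$. So the contraction principle gives a solution for a time that
depends only on $\|\g_0\|_{(s)}$. Gronwall's inequality gives uniqueness, and also
Lipschitz dependence on the data as long as the norms stay bounded.

The potential $\rho(t)$ is continuous in $L^\infty$, and it is a locally bounded
multiplier of $H^j$ for $0\le j\le s$. Therefore $W(t)^{\pm1}$ are bounded in these
spaces, and $W(t)\vp$ belongs to $C(H^2)\cap C^1(L^2)$ for $\vp\in H^2$.
Differentiating $\la\g W\vp,W\psi\ra$ for $\vp,\psi\in H^2$ we obtain (\ref{2.8}).

Finally, $\|U(t)\|=\|\g_0\|^{1/2}$, $\ \|\g(t)\|_{(j)}=\|U(t)\|_j^2$, and
\[
\|U(t)\|_j\le\|U(0)\|_j+2\Big|\int_0^t\|\rho U\|_j\,d\tau\Big|.
\]
The function $1/((1+y)\log(e+y))$ is not integrable at infinity. So by (\ref{2.4})
a bound for $\|U\|_{j-1}$ on a bounded interval implies a bound for $\|U\|_j$ there.
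It remains to take $j=2,\dots,s$.
\end{proof}

Let $Q$ be a bounded operator and $\k>0$. Put
\[
G_\k Q=\int_\BR\pi_\k(\xi)e^{i\xi x}Qe^{-i\xi x}d\xi,\qquad
\pi_\k(\xi)=\frac{\k}{\pi(\k^2+\xi^2)}.
\]
Thus $G_\k$ multiplies the kernel by $e^{-\k|x-y|}$. We have $\|G_\k Q\|\le\|Q\|$,
and $G_\k Q\to Q$ strongly as $\k\to0$. If the kernel of $Q$ is bounded, let
$S_\k Q$ be the operator with the kernel
\[
w_\k(x-y)Q(x,y),\qquad w_\k(r)=\tfrac12\,{\rm sgn}(r)\,e^{-\k|r|}.
\]

\begin{La}\label{L2}
If $\|Q\|\le m$ and $|Q(x,y)|\le mp$, then
\begin{equation}\label{2.10}
\|S_\k Q\|\le m\Big(1+\frac1\pi\log_+\frac p\k\Big).
\end{equation}
\end{La}

\begin{proof}
Put $\nu=\max(\k,p)$. Since $\|w_\nu\|_{L^1}=1/\nu$, Schur's test gives
$\|S_\nu Q\|\le m$. Further,
\[
w_\k(r)-w_\nu(r)=\frac12\int_\k^\nu re^{-\tau|r|}d\tau
=\frac i2\int_\k^\nu\!\!\int_\BR\pi_\tau'(\xi)e^{i\xi r}d\xi\,d\tau,
\qquad \|\pi_\tau'\|_{L^1}=\frac2{\pi\tau}.
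\]
Multiplication of the kernel by $e^{i\xi(x-y)}$ is a unitary conjugation. Hence
$\|S_\k Q-S_\nu Q\|\le(m/\pi)\log(\nu/\k)$.
\end{proof}

For a solution $\g$ as in Proposition \ref{P1} introduce the operators
\[
L_\k(t)=D+i\s S_\k\g(t),
\]
which are self-adjoint on $H^1$. They satisfy the Lax equation up to an error of
order $\k$, with no logarithm.

\begin{Pn}\label{P2}
On $H^1$ we have
\begin{equation}\label{2.11}
W(t)^*L_\k(t)W(t)=L_\k(0)-i\s\k\int_0^tW(\tau)^*\,G_\k[D,\g(\tau)]\,W(\tau)\,d\tau.
\end{equation}
\end{Pn}

\begin{proof}
The kernel $\g(x,y)=\la u(y),u(x)\ra$ is of class $C^1$. Its derivatives
$\p_x^2\g$ and $\p_y^2\g$ are locally square integrable, because
$\p_x^2\g(\cdot,y)=\p^2Uu(y)$. In the sense of distributions,
\[
i\p_t\g=\big(-\p_x^2+\p_y^2+2\s\rho(x)-2\s\rho(y)\big)\g.
\]
The function $h=(\p_x+\p_y)\g$ is the kernel of $[\p,\g]$. It is continuous,
$h(x,x)=\rho'(x)$, and $(\p_x-\p_y)h\in L^2_{\rm loc}$. Since $\p_x+\p_y$
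annihilates $w_\k(x-y)$, we have
\[
(\p_x^2-\p_y^2)(w_\k\g)=(\p_x-\p_y)(w_\k h)=w_\k(\p_x^2-\p_y^2)\g+2w_\k'h.
\]
Here $2w_\k'(r)=2\delta(r)-\k e^{-\k|r|}$. It follows that
\[
i\p_t(S_\k\g)-[\cH,S_\k\g]=2\rho'-\k\,G_\k[\p,\g].
\]
On the other hand, $[\cH,D]=2i\s\rho'$. The terms with $\rho'$ cancel, and we get
\[
i\frac d{dt}\la L_\k\vp,\psi\ra=\la L_\k\vp,\cH\psi\ra-\la\cH\vp,L_\k\psi\ra
+\s\k\big\la(G_\k[D,\g])\vp,\psi\big\ra
\]
for test functions $\vp,\psi$. The right-hand side is jointly continuous in $t$ and
in $\vp,\psi\in H^2$, so the identity extends to $H^2$. Differentiating
$\la L_\k W\vp,W\psi\ra$ we obtain (\ref{2.11}) on $H^2$, and by density on $H^1$.
\end{proof}

\begin{Tm}\label{T1}
Let $\s=\pm1$, and let $\g_0\ge0$ be a non-zero operator with
$\|\g_0\|_{(s)}<\infty$, $s\ge2$. Then (\ref{1.1}) has a unique solution of class
$s$ on the whole real axis. For bounded times and bounded sets of data it depends
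on $\g_0$ Lipschitz continuously in $\|\cdot\|_{(s)}$. With $m=\|\g_0\|$ and
$p(t)=m^{-1/2}\|D\g(t)^{1/2}\|$ we have
\begin{equation}\label{2.12}
\rho(t,x)\le m\,p(t),\qquad p(t)\le6p(0)+15m+4m\log_+(m^2|t|).
\end{equation}
\end{Tm}

\begin{proof}
By (\ref{2.8}), $\|U(t)\|=m^{1/2}$ and $\|DU(t)\|=m^{1/2}p(t)$. So (\ref{2.1})
gives $|\g(t,x,y)|\le mp(t)$, and also $\|[D,\g(t)]\|\le2mp(t)$. Apply both sides
of (\ref{2.11}) to $\g_0^{1/2}$. We obtain
\[
\|L_\k(t)U(t)\|\le\|L_\k(0)U(0)\|+2\k m^{3/2}\Big|\int_0^tp(\tau)d\tau\Big|,
\]
and therefore
\[
p(t)\le p(0)+\|S_\k\g(t)\|+\|S_\k\g_0\|+2\k m\Big|\int_0^tp(\tau)d\tau\Big|.
\]
Fix $t_1\ne0$ in the interval of existence. Let $\ov p$ be the supremum of $p$
between $0$ and $t_1$, and choose $\k=1/(4m|t_1|)$. By Lemma \ref{L2},
\[
\frac{\ov p}2\le p(0)+2m+\frac{2m}\pi\log_+(4m|t_1|\ov p).
\]
Since $\log_+(4y)\le y/2+1.1$ for $y\ge0$, the last logarithm does not exceed
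$\log_+(m^2|t_1|)+\ov p/(2m)+1.1$. Thus
\[
\Big(\frac12-\frac1\pi\Big)\ov p\le p(0)+2.71\,m+\frac{2m}\pi\log_+(m^2|t_1|),
\]
which implies (\ref{2.12}). The other statements now follow from Proposition
\ref{P1} and its proof.
\end{proof}

We do not know whether the logarithm in (\ref{2.12}) can be omitted in general. For
the density it can be omitted under a mild condition on the correlations. Define
the triangular part of an operator $Q$ by
\[
(TQ)\vp(x)=\int_{-\infty}^xQ(x,y)\vp(y)\,dy.
\]
If $T\g$ is bounded in $L^2$, put
\begin{equation}\label{2.13}
S_0\g=T\g-\tfrac12\g,\qquad L=D+i\s S_0\g.
\end{equation}
The operator $S_0\g$ has the kernel $\frac12{\rm sgn}(x-y)\g(x,y)$, and $L$ is
self-adjoint on $H^1$.

\begin{Tm}\label{T2}
Under the conditions of Theorem \ref{T1}, suppose that $T\g_0$ is bounded. Then
$T\g(t)$ is bounded for every $t$, and
\begin{equation}\label{2.14}
L(t)=W(t)L(0)W(t)^*.
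\end{equation}
For all real $t$, $x$ and $\xi$ we have
\begin{equation}\label{2.15}
\rho(t,x)\le\frac{m^2}4+m^{1/2}\,\big\|(L(0)-\xi)\g_0^{1/2}\big\|.
\end{equation}
\end{Tm}

\begin{proof}
Step 1. Fix $t$. By (\ref{2.11}) and (\ref{2.12}),
\[
i\s S_\k\g(t)=(WDW^*-D)+i\s W(S_\k\g_0)W^*+O(\k)
\]
in the operator norm. Taking one value of $\k$ we see that $WDW^*-D$ is bounded.
Moreover, $S_\k\g_0=G_\k(S_0\g_0)\to S_0\g_0$ strongly as $\k\to0$. Hence
$S_\k\g(t)$ converges strongly to a bounded operator. Testing on compactly supported
functions shows that the limit is $S_0\g(t)$. This proves (\ref{2.14}).

Step 2. We show that at each time, for $\psi\in H^1$,
\begin{equation}\label{2.16}
|\psi(x)|^2\le\|\psi\|\,\|(L-\xi)\psi\|+\frac m4\|\psi\|^2.
\end{equation}
Let $\psi_-$ and $\psi_+$ be the restrictions of $\psi$ to $(-\infty,x)$ and
$(x,\infty)$, extended by zero. Then
\[
|\psi(x)|^2=\Re\la\psi',\psi_--\psi_+\ra,\qquad
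\psi'=i(L-\xi)\psi+i\xi\psi+\s(S_0\g)\psi.
\]
The first term of $\psi'$ contributes at most $\|\psi\|\,\|(L-\xi)\psi\|$, and the
second contributes zero. The operator $S_0\g$ is skew-adjoint, and its blocks
between the two semi-axes coincide with those of $\pm\g/2$. So
\[
\Re\la(S_0\g)\psi,\psi_--\psi_+\ra=-\Re\la\g\psi_+,\psi_-\ra
=-\Re\la(\g-\tfrac m2)\psi_+,\psi_-\ra.
\]
As $0\le\g\le m$, the modulus of this expression is at most
$\frac m2\|\psi_+\|\,\|\psi_-\|\le\frac m4\|\psi\|^2$, and (\ref{2.16}) follows.

Step 3. We have $\rho(t,x)=\sup_{\|f\|=1}|(U(t)f)(x)|^2$. By (\ref{2.14}),
\[
(L(t)-\xi)U(t)=W(t)(L(0)-\xi)\g_0^{1/2}.
\]
So (\ref{2.16}) with $\psi=U(t)f$ gives (\ref{2.15}).
\end{proof}

\begin{Ee}\label{E1}
Let $\s=-1$, $c>0$, $\psi(x)=c/\cosh cx$ and $\g_0=\la\cdot,\psi\ra\psi$. This is the
soliton, a stationary solution of (\ref{1.1}). Here $m=2c$ and
$iL\psi=\psi'+c\tanh(cx)\psi=0$. Since $\rho(t,0)=c^2=m^2/4$, inequality
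(\ref{2.15}) with $\xi=0$ turns into an equality.
\end{Ee}

By Schur's test, $T\g_0$ is bounded whenever
\[
\int_0^\infty\sup_x|\g_0(x+r,x)|\,dr<\infty.
\]
It remains bounded if a Hilbert--Schmidt operator is added to $\g_0$. For localized
perturbations, the setting of \cite{AAPS}, we get the following statement.

\begin{Cy}\label{C1}
Let $P\ge0$ be any Schwartz function, and let $\g_0=P(D)+Q_0\ge0$, where
$\jD^sQ_0\jD^s$ is a Hilbert--Schmidt operator. Then the solution is global,
$\rho$ is bounded on $\BR^2$, and $\jD^s(\g(t)-P(D))\jD^s$ is a Hilbert--Schmidt
operator for every $t$.
\end{Cy}

\begin{proof}
Only the last statement needs a proof. With $\rho$ regarded as given,
$Q=\g-P(D)$ solves the linear equation
\[
i\p_tQ=[-\p_x^2+2\s\rho,Q]+2\s[\rho_Q,P(D)].
\]
By (\ref{2.9}) its solution is unique in the norm $\|\cdot\|_{(s)}$. It is also
globally solvable in the space of kernels $H^s\otimes H^s$. Indeed, $\rho$ is a
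multiplier of $H^s$, and $v\mapsto[v,P(D)]$ is bounded from $H^s$ into this space.
The map $Q\mapsto\rho_Q$ is bounded in the opposite direction, by the
Cauchy--Schwarz inequality and
$\int(1+k^2)^{-s}(1+(k+q)^2)^{-s}dk\le C(1+q^2)^{-s}$.
\end{proof}

\begin{Rk}\label{R1}
The unitary dilation $x=\hbar x'$, together with $t=\hbar t'$, transforms the
semiclassical equation
\[
i\hbar\p_t\g=[-\hbar^2\p_x^2+2\s\rho^\hbar,\g],\qquad\rho^\hbar(x)=\hbar\g(x,x),
\]
into (\ref{1.1}). It commutes with $T$. So (\ref{2.15}) holds for $\rho^\hbar$, with
$\hbar D$ in the place of $D$, and Theorem \ref{T3} below is transferred in the same
way. For instance, let $\g_0=wP(\hbar D)\ov w$, where $P\ge0$ is a Schwartz function
and $w,w',w''$ are bounded. Then $\rho^\hbar$ is bounded uniformly in $t$, $x$ and
$0<\hbar\le1$. No stability condition is needed for this, although the limiting
Vlasov--Benney equation is in general ill posed \cite{HN}.
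\end{Rk}

\section{Stable case}

Fix a Schwartz function $P\ge0$. The state $\g_*=P(D)$ has the kernel $\Gamma(x-y)$
and the density $\rho_*$, where
\[
\Gamma(r)=\frac1{2\pi}\int_\BR P(\xi)e^{i\xi r}d\xi,\qquad\rho_*=\Gamma(0).
\]
Instead of $L$ we now use the operator
\begin{equation}\label{3.1}
A=D+i\s T\g=L+\frac{i\s}2\g,\qquad A-A^*=i\s\g.
\end{equation}
For $\g=\g_*$ it equals $A_*=a(D)$, where
\begin{equation}\label{3.2}
a(k)=k+i\s\int_0^\infty\Gamma(r)e^{-ikr}dr,\qquad\Im k\le0.
\end{equation}

\begin{Dn}\label{D2}
The spectrum $P$ is called Penrose stable if
\begin{equation}\label{3.3}
\frac{a(k+q)-a(k)}q\ne0\qquad(\Im k\le0,\ q\in\BR),
\end{equation}
where the quotient is understood as $a'(k)$ for $q=0$.
\end{Dn}

For $\Im k<0$ the quotient equals
\[
1-\frac\s{2\pi}\int_\BR\frac{P(\xi)\,d\xi}{(k-\xi)(k+q-\xi)}.
\]
This is the dispersion function of the linearized equation at the wave number $q$
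and the frequency $q(2k+q)$. Thus (\ref{3.3}) is the usual condition of linear
stability; compare \cite{Al,AAPS}.

Denote by $\Omega$ the image of the closed lower semi-plane under $a$, and put
$d(z)={\rm dist}(z,\Omega)$. Fix $z_0=i\eta$ with $\eta>2+\sup|a(k)-k|$. Then
$d(z_0)>2$.

\begin{La}\label{L3}
Suppose that (\ref{3.3}) holds for real $k$. Then it holds for $\Im k\le0$, and
$\Omega$ is the closed domain lying below the smooth simple curve $a(\BR)$. There is
a complex measure $\mu$ on $\BC\setminus\Omega$ such that
\begin{equation}\label{3.4}
\int\Big(1+|z|+\frac1{d(z)}\Big)^nd|\mu|(z)<\infty\quad\text{for all }n,
\qquad\int d\mu=-\s\rho_*,
\end{equation}
\begin{equation}\label{3.5}
k=a(k)+\int\frac{d\mu(z)}{a(k)-z}\qquad(k\in\BR).
\end{equation}
\end{La}

\begin{proof}
Put $\alpha(k)=a(k)-k$. Integration by parts in (\ref{3.2}) gives a full asymptotic
expansion $\alpha=\s\rho_*/k+\dots$ in powers of $1/k$. It is valid in the closed
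lower semi-plane and may be differentiated. The variable $\tau=1/(k-i)$ maps this
semi-plane, together with $\infty$, onto a closed disc $\Delta$ with $0\in\p\Delta$.
By the expansion, $\alpha$ is a smooth function of $\tau\in\Delta$. The same is true
for
\[
\frac1{a(k)-z_0}=\frac\tau{1+\tau(\alpha+i-z_0)}.
\]
This function is holomorphic inside $\Delta$. By our assumption it is injective on
$\p\Delta$ and has a non-zero derivative there. By the argument principle it is a
diffeomorphism of $\Delta$ onto a closed Jordan domain $\Omega_1$ with smooth
boundary, and $0\in\p\Omega_1$. This proves the first two statements.

Regard $-\alpha$ as a function $f$ on $\Omega_1$. It is smooth, it is holomorphic in
the interior, and $f(0)=0$. Extend it to a function $f\in C_c^\infty(\BC)$. Then
$\ov\p f$ is smooth and vanishes on $\Omega_1$. Hence
$|\ov\p f|\le C_nd_1^{\,n}$ for all $n$, where $d_1$ is the distance to $\Omega_1$.
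Subtract the Cauchy--Pompeiu formulas for $f$ at $\zeta_1=1/(a(k)-z_0)$ and at $0$.
With $z=z_0+1/\zeta$ and the area measure $d\lambda$, the result is
\[
k-a(k)=\frac1\pi\int\ov\p f(\zeta)\Big(\frac1{\zeta_1-\zeta}+\frac1\zeta\Big)d\lambda(\zeta)
=-\frac1\pi\int\frac{\ov\p f(\zeta)}{\zeta^2}\,\frac{d\lambda(\zeta)}{a(k)-z}.
\]
This is (\ref{3.5}), where $\mu$ is the image of
$-\pi^{-1}\zeta^{-2}\,\ov\p f\,d\lambda$ under $\zeta\mapsto z$. On the support of $f$
we have $|z-z_0|=1/|\zeta|\le1/d_1(\zeta)$ and $d(z)\ge c\,d_1(\zeta)$. So the
integrals in (\ref{3.4}) converge. To find the total mass, multiply (\ref{3.5}) by
$a(k)$ and let $k\to\infty$, using $|a/(a-z)|\le1+|z|/d(z)$.
\end{proof}

\begin{Ee}\label{E2}
Condition (\ref{3.3}) holds for both signs if $\int_0^\infty r|\Gamma(r)|dr<1$. It
also holds if $\s=1$ and $P'$ has exactly one zero, as for the Fermi--Dirac and
Gaussian spectra. Indeed, $\Im a=P/2$ on $\BR$. So for real $k$ the quotient can
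vanish only if $P(k)=P(k+q)$ and $q\ne0$, or if $P'(k)=0$ and $q=0$. In both cases
it equals
\[
1-\frac1{2\pi}\int_\BR\frac{P(\xi)-P(k)}{(k-\xi)(k+q-\xi)}\,d\xi\ge1.
\]
\end{Ee}

\begin{Tm}\label{T3}
Let $\s=\pm1$, and let $P$ be Penrose stable. There is $\ve_0>0$, and for every
$\ell\ge0$ there is $C_\ell$, depending only on $P$, $\s$ and $\ell$, with the
following property. If $\g_0\ge0$, $\|\g_0\|_{(2)}<\infty$ and
\begin{equation}\label{3.6}
\ve:=\|\g_0-\g_*\|_{(1)}+\|T(\g_0-\g_*)\|\le\ve_0,
\end{equation}
then the solution of (\ref{1.1}) satisfies
\begin{equation}\label{3.7}
|\g(t,x,y)-\Gamma(x-y)|\le C_\ell\,\ve\qquad(t\in\BR,\ |x-y|\le\ell).
\end{equation}
In particular, $|\rho(t,x)-\rho_*|\le C_0\,\ve$ for all $t$ and $x$.
\end{Tm}

\begin{proof}
By (\ref{3.5}), a certain function of $A_*$ equals $D$ and so is self-adjoint. We
shall show that nearly the same function of $A(t)$ is almost self-adjoint for all
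$t$, and then recover $\g(t)$ from it. We may assume that $0<\ve\le\ve_0\le1$.
Constants will not depend on $t$ or $\g_0$. By Theorem \ref{T2} and (\ref{3.6}),
\begin{equation}\label{3.8}
|\g(t,x,y)|\le C,\qquad A(t)=W(t)A(0)W(t)^*.
\end{equation}

Step 1. Put $R(t,z)=(A(t)-z)^{-1}$ and $R_*(z)=(A_*-z)^{-1}$. We have
$\|R_*(z)\|\le1/d(z)$ and $\|A(0)-A_*\|\le\ve$. By (\ref{3.8}), $R(t,z)$ exists for
$d(z)>\ve$ and all $t$. For $d(z)>2\ve$,
\begin{equation}\label{3.9}
\|R(t,z)\|\le\frac2{d(z)},\qquad\|R(0,z)-R_*(z)\|\le\frac{2\ve}{d(z)^2}.
\end{equation}

Call an operator causal if, for every $x$, it preserves the space of functions
vanishing on $(-\infty,x)$. The operator $T\g(t)$ is causal, and so is $(D-z)^{-1}$
for $\Im z>0$. By the Neumann series, $R(t,z)$ is causal for large $\Im z$. The
curve $a(\BR)$ is smooth and simple, and $a'\to1$, $a''\to0$ at infinity. So it has a
tubular neighbourhood of constant width. If $\ve_0$ is small, the set
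$\{d(z)>\ve\}$ is therefore connected. By analytic continuation $R(t,z)$ is causal
on all this set. In the same way $R_*(z)$ is causal for $z\notin\Omega$.

The equation $(A-z)\psi=\vp$ reads $\psi'=iz\psi+\s(T\g)\psi+i\vp$. For compactly
supported $\vp$, causality makes it a Volterra problem with zero data on the left.
Hence $R(t,z)$ has a kernel which vanishes for $x<y$, and for $x\ge y$ is the
solution $r=r(z;x,y)$ of
\begin{equation}\label{3.10}
r(z;x,y)=ie^{iz(x-y)}+\s\int_y^xe^{iz(x-x_1)}\int_y^{x_1}\g(t,x_1,x_2)\,r(z;x_2,y)\,dx_2\,dx_1.
\end{equation}
The kernel $r_*$ of $R_*(z)$ solves the same equation with $\g_*$. Put
\[
\omega(h)=\sup_y|\g(t,y+h,y)-\Gamma(h)|\qquad(h\ge0).
\]
Outside $\Omega$ the imaginary part of $z$ is bounded below. So (\ref{3.8}) and
Gronwall's inequality, applied to (\ref{3.10}) and to the difference of the two
equations, give for $0\le x-y\le\ell$
\begin{equation}\label{3.11}
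|r|+|r_*|\le C_\ell,\qquad|r-r_*|\le C_\ell\int_0^{x-y}\omega(h)\,dh,
\end{equation}
uniformly in $z\notin\Omega$.

Step 2. Let $\mu_\ve$ be obtained from $\mu$ by moving all the mass of the set
$\{d(z)\le2\ve\}$ to the point $z_0$. By (\ref{3.4}),
\begin{equation}\label{3.12}
\int d\mu_\ve=-\s\rho_*,\qquad
\int_{d(z)\le2\ve}(1+|z|)^2\Big(1+\frac1{d(z)}\Big)d|\mu|\le C\ve.
\end{equation}
Introduce the operators
\begin{equation}\label{3.13}
M(t)=A(t)+\int R(t,z)\,d\mu_\ve(z),\qquad N(t)=\Im M(t).
\end{equation}
We claim that $N(t)$ has a continuous kernel and
\begin{equation}\label{3.14}
|N(t,x,y)|\le C\ve\qquad\text{for all }t,x,y.
\end{equation}

Put $F=A-z_0$ and $B=F^{-1}$. The resolvent identity, used twice, gives
\[
R(z)=B+(z-z_0)B^2+(z-z_0)^2BR(z)B.
\]
Therefore
\[
\int R\,d\mu_\ve=-\s\rho_*B+B\Psi B,\qquad
\Psi:=\int\big((z-z_0)+(z-z_0)^2R(z)\big)d\mu_\ve(z).
\]
By (\ref{3.1}) the operator $J=F^*-F=i(2\eta-\s\g)$ is bounded. We have
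$B-B^*=BJB^*$, that is, $B=(I+BJ)B^*$. Further, $\g=BZB^*$ with the bounded
operator
\[
Z=(F\jD^{-1})\,(\jD\g\jD)\,(F\jD^{-1})^*.
\]
Since $\Im A=\s\g/2$, these relations yield
\begin{equation}\label{3.15}
N=BYB^*,\qquad
Y:=\frac\s2Z-\frac{\s\rho_*}{2i}J+\Im\big(\Psi(I+BJ)\big).
\end{equation}
In view of (\ref{2.8}) and (\ref{3.8}), each of $B$, $J$, $\Psi$ and $Z=F\g F^*$
evolves by conjugation with $W(t)$. Hence $\|Y(t)\|=\|Y(0)\|$.

Define $B_*$, $J_*$, $\Psi_*$, $Z_*$, $Y_*$ by the same formulas, with $\g_*$ and
$\mu$ in the place of $\g$ and $\mu_\ve$. The integrals converge by (\ref{3.4}).
By (\ref{3.5}) the corresponding operator $M_*$ equals $D$. So $B_*Y_*B_*^*=0$, and
$Y_*=0$ because $B_*$ is injective. From (\ref{3.6}) and (\ref{3.9}) we get
\[
\|B(0)-B_*\|+\|J(0)-J_*\|+\|Z(0)-Z_*\|\le C\ve.
\]
The atom at $z_0$ does not contribute to $\Psi$. So (\ref{3.4}), (\ref{3.9}) and
(\ref{3.12}) give $\|\Psi(0)-\Psi_*\|\le C\ve$. It follows that
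$\|Y(t)\|=\|Y(0)-Y_*\|\le C\ve$.

For $\psi=B\vp$ we have $\|\psi\|\le\|\vp\|$ and
$L\psi=\vp+z_0\psi-\frac{i\s}2\g\psi$. Thus (\ref{2.16}) implies
$|\psi(x)|\le C\|\vp\|$. In other words, $(B\vp)(x)=\la\vp,b(x)\ra$, where $b$ is
continuous and $\|b(x)\|\le C$ for all $t$ and $x$. By (\ref{3.15}),
$N(x,y)=\la Yb(y),b(x)\ra$, and (\ref{3.14}) is proved.

Step 3. By Step 1 the kernel of $M-D$ vanishes for $x<y$. So the kernel of its
adjoint vanishes for $x>y$. As $2iN=(M-D)-(M-D)^*$, we obtain for $x>y$
\[
2iN(t,x,y)=i\s\g(t,x,y)+\int r(z;x,y)\,d\mu_\ve(z).
\]
Similarly, $M_*=D$ gives
\[
0=i\s\Gamma(x-y)+\int r_*(z;x,y)\,d\mu(z).
\]
By continuity both identities hold for all $x\ge y$. Subtract them, and use
(\ref{3.11}), (\ref{3.14}) and the fact that the total variation of $\mu-\mu_\ve$ is
at most $C\ve$. We arrive at
\[
\omega(h)\le C_\ell\,\ve+C_\ell\int_0^h\omega(h_1)\,dh_1\qquad(0\le h\le\ell).
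\]
The function $\omega$ is bounded, so Gronwall's inequality proves (\ref{3.7}) for
$x\ge y$. The case $x<y$ follows from $\g=\g^*$.
\end{proof}

\begin{Ee}\label{E3}
Let $\g_0=wP(D)\ov w$, where $w$ and its first two derivatives are bounded. The
modulation $w$ may be periodic, quasi-periodic, or have no structure at all. Since
$T\g_0=w(T\g_*)\ov w$, Theorems \ref{T1} and \ref{T2} give a global solution with
bounded density for every Schwartz function $P\ge0$. If $P$ is Penrose stable and
$w$ is close to $1$ in $C^1$, then Theorem \ref{T3} gives
\[
\sup_{t,x}|\rho(t,x)-\rho_*|\le C\big(\|w-1\|_\infty+\|w'\|_\infty\big).
\]
\end{Ee}

\end{document}
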